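# Rational growth for every generating set: Sol manifolds, abelian-by-cyclic groups and Seifert manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fundamental group of every closed Sol manifold has rational growth series with respect to every finite generating set. The same holds for $\mathbb Z^d\rtimes_M\mathbb Z$ whenever $M$ has no eigenvalue of modulus one, for the solvable Baumslag–Solitar groups, and for lamplighter groups. In contrast, the fundamental group of every closed $\mathbb H^2\times\mathbb R$ or $\widetilde{SL}_2$ manifold has a generating set with transcendental growth series. For oriented circle bundles over closed oriented hyperbolic surfaces, we also construct a generating set with rational growth series.

## 1. Introduction

The growth series of a group $G$ with respect to a finite symmetric generating set $S$ is $\sum_{g\in G}x^{|g|_S}$. The group is *pan-rational* if this series is a rational function for every $S$.

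### Previous results

Hyperbolic groups (Cannon [Ca]), virtually abelian groups (Benson [Be]) and the integer Heisenberg group (Duchin–Shapiro [DS]) are pan-rational. To my knowledge, no non-hyperbolic group of exponential growth was known to be pan-rational.

For solvable groups of exponential growth, rationality was known for particular generating sets:

- Brazil [Bz] and Collins–Edjvet–Gill [CEG] treated $BS(1,n)$, and Johnson [Jo] treated lamplighter groups.
- Putman [Pu], building on ideas of Grayson, proved that every Sol manifold group has a finite-index subgroup with a rational growth series.
- Parry [Pa] and Choi–Ho–Pengitore [CHP] treated specific torus bundle groups of even and odd trace, respectively.
- Bregman [Br] extended Putman's theorem to $\mathbb Z^d\rtimes_M\mathbb Z$, where $M\in SL_d(\mathbb Z)$ has distinct eigenvalues off the unit circle. His result also concerns one generating set of a finite-index subgroup.

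Rationality can depend on the generating set. Stoll [St] showed this for higher Heisenberg groups, and Bodart [Bo] for certain central extensions of the lamplighter group. For $\widetilde{SL}_2$ manifolds there is partial work of Shapiro [Sh]. Putman identifies $\widetilde{SL}_2$ as the last Thurston geometry without a general theorem, and asks whether such groups have rational growth for some generating set.

### New results

**Theorem A.** *Let $G$ be a finitely generated group with a finite-index subgroup $A\rtimes\langle t\rangle$, where $A$ is abelian and $t$ has infinite order. Suppose that the $\mathbb Z[t^{\pm1}]$-module $A$ is annihilated by a Laurent polynomial $f$ with no zero on the unit circle. Then $G$ is pan-rational.*

Theorem A covers the following groups, and every group containing one of them with finite index:

- $\mathbb Z^d\rtimes_M\mathbb Z$ for every $M\in GL_d(\mathbb Z)$ without eigenvalues of modulus one. This answers Putman's Question 2 for all generating sets, and it covers all closed Sol manifold groups.
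- $BS(1,n)$ for $|n|\ge2$, with $f=t-n$.
- $F\wr\mathbb Z$ for $F$ finite abelian, with $f=|F|$.

The condition on $f$ cannot be dropped (Proposition 7.1).

**Theorem B.** *Let $1\to\mathbb Z\to G\to H\to1$ be exact, where $H$ is a non-elementary hyperbolic group with no non-trivial finite normal subgroup. Then $G$ has a finite generating set whose growth series is transcendental.*

Examples include $F_2\times\mathbb Z$, the braid group $B_3$, and the fundamental groups of all closed $\mathbb H^2\times\mathbb R$ and $\widetilde{SL}_2$ manifolds. In particular, the remark in [Pu, §6] that $\mathbb H^2\times\mathbb R$ manifold groups are pan-rational is incorrect.

**Theorem C.** *The fundamental group of every oriented circle bundle over a closed oriented surface of genus at least $2$ has a finite generating set whose growth series is rational.*

Every closed $\widetilde{SL}_2$ manifold is finitely covered by such a bundle [Sc], so Putman's virtual rationality theorem holds in the remaining geometry.

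The geometries of exponential growth are $\mathbb H^3$, Sol, $\mathbb H^2\times\mathbb R$ and $\widetilde{SL}_2$. Theorems A and B, together with Cannon's theorem, therefore give a classification.

**Corollary D.** *Let $M$ be a closed geometric $3$-manifold whose fundamental group has exponential growth. Then $\pi_1M$ is pan-rational if and only if the geometry of $M$ is $\mathbb H^3$ or Sol.*

Bodart [Bo, §3] gives central extensions of $\mathbb Z/2\wr\mathbb Z$ by $\mathbb Z/2$ that have a non-computable growth series. They are quasi-isometric to $\mathbb Z/2\wr\mathbb Z$, so Theorem A confirms an expectation of Putman.

**Corollary E.** *Pan-rationality is not a quasi-isometry invariant.*

**Methods.** For Theorem A we follow Putman in using a regular language that does not consist of words in the generators. We record only how often a word uses each edge of a periodic graph. Two cut-and-paste arguments then replace the explicit length formula of [Pu, Br]. Lemma 2.1 is a variant of the fellow-traveller arguments of [NS, Pu], and Lemma 3.1(b) is a version of the finiteness of carries in numeration systems [Fr]. For Theorems B and C we study highest lifts of geodesics, an idea related to the maximising sections of Neumann–Reeves [NR].

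Implied constants may depend on the group and the generating set.

## 2. A selection lemma

Let $\Sigma$ be a finite alphabet with a blank symbol. A *configuration* is a map $\xi:\mathbb Z\to\Sigma$ that is blank outside a finite set. Encode it by the words
$$\xi_{-i}\cdots\xi_{-1}\,|\,\xi_0\cdots\xi_j\qquad(i,j\ge0)$$
that include all its non-blank letters. A set of configurations is *regular* if the encodings of its members form a regular language. A tuple of configurations is a configuration over the product alphabet.

We use two standard facts.

First, regular sets are closed under Boolean operations and quantification over configurations [E+, Chapter 1].

Second, let $\alpha:\Sigma\to\mathbb Z_{\ge0}$ and $\beta:\Sigma\to\mathbb Z$ vanish on the blank, and extend them additively to configurations. Suppose a regular set $\Omega$ has finitely many elements with each value of $\alpha$. Then
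$$\sum_{\xi\in\Omega}x^{\alpha(\xi)}\quad\text{and}\quad\sum_{\xi\in\Omega}\beta(\xi)x^{\alpha(\xi)}\quad\text{are rational.}\tag{2.1}$$
Indeed, the transfer-matrix method applied to shortest encodings shows that $\sum x^{\alpha(\xi)}y^{\beta(\xi)}$ is rational. One then evaluates or differentiates at $y=1$.

**Lemma 2.1.** *Let $\Omega$ be a regular set with an equivalence relation $\sim$ and a cost function $c:\Omega\to\mathbb Z$. Assume that each class has a finite non-empty set of elements of least cost, called optimal. Suppose each pair $\xi\sim\eta$ is assigned a configuration $\delta$ over a fixed finite set of integers, with blank $0$, such that:*

1. *the set of triples $(\xi,\eta,\delta)$ is regular, and $\sum_i\delta_i=c(\xi)-c(\eta)$;*
2. *for some constant $C\geq 0$, the partial sums $D_k=\sum_{i<k}\delta_i$ are all at most $C$ if $\xi$ is optimal, and all at least $-C$ if $\eta$ is optimal.*

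*Then some regular set consists of exactly one optimal element from each class.*

*Proof.* We claim that $\xi$ is not optimal if and only if there is $\eta\sim\xi$ for which one of the following holds:

- $(D_k)$ leaves $[-C,C]$, and its first value outside this interval is positive;
- $(D_k)$ stays in $[-C,C]$, and its final value is positive.

Either alternative shows that $\xi$ is not optimal, by (2) and (1) respectively. Conversely, if $\xi$ is not optimal, take $\eta$ optimal. Then $(D_k)$ never drops below $-C$ and ends positive, so one of the alternatives holds.

A finite automaton can check both alternatives. Hence the optimal elements form a regular set. From each class, select the optimal element that is lexicographically first. This is again a regular condition. ∎

## 3. Proof of Theorem A

Fix any finite symmetric generating set $S$ of $G$, and put $R=\mathbb Z[t^{\pm1}]$.

### 3.1 A labelled periodic graph

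Choose representatives $r$, including $1$, for the right cosets of $A\rtimes\langle t\rangle$. Let $V$ be the set of elements $t^kr$, and call $k$ the *level* of $t^kr$. Every element of $G$ is uniquely a product $av$ with $a\in A$ and $v\in V$.

For $v\in V$ and $s\in S$, write $vs=av'$ and draw a directed edge $e$ from $v$ to $v'$ with *label* $\ell(e)=a$. Left multiplication by $t$ acts on this graph with finitely many orbits of edges, and $\ell(te)=t\cdot\ell(e)$ in the module $A$.

The label of a path is the sum of the labels of its edges. Words in $S$ correspond to paths starting at $1$, and a path to $v$ with label $a$ represents $av$.

Replacing $t$ by a power $t^n$, we may assume that each edge changes the level by at most one. The hypothesis survives this replacement, because $\prod_{\zeta^n=1}f(\zeta t)$ lies in $\mathbb Z[t^{\pm n}]$, is a multiple of $f$ in $R$, and has no zero on the unit circle. Define the level of an edge to be the smaller of the levels of its endpoints.

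For $v,v'\in V$ of levels $k,k'$, a shortest word for $v^{-1}v'$ gives a path from $v$ to $v'$ with label $0$ and length $O(1+|k-k'|)$. We call this path a *connector*.

Let $\mathcal C$ be the free abelian group on the edges, and call its elements *chains*. It is a free $R$-module on the finitely many edges of level $0$, and $\ell$ extends to an $R$-linear map $\mathcal C\to A$. The chain of a path is the sum of its edges, with multiplicity. For $c\in\mathcal C$, we write $c_k$, $c_{<k}$ and $c_{\ge k}$ for the parts of $c$ at the indicated levels. Norms of chains and polynomials are norms of their coefficient vectors.

### 3.2 Digits and carries

**Lemma 3.1.**

(a) *If $c\in\mathcal C$ is supported on an interval $I$ of levels and $k\in I$, then $\ell(c)$ is the label of a loop at $t^k$ of length $O(|I|+\log(2+\|c\|_1))$.*

(b) *For every $B$ there is a finite set $F_B\subset A$ with the following property. If $\ell(c)=0$ and $\|c\|_\infty\le B$, then $t^{-k}\ell(c_{<k})\in F_B$ for all $k$.*

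*Proof.* The function $1/f$ is holomorphic near the unit circle. Its Laurent expansion $u=\sum u_jt^j$ there has real coefficients that decay exponentially in $|j|$. In particular,
$$\|q\|_\infty\le\|u\|_1\|fq\|_\infty\qquad(q\in R).\tag{3.1}$$

Given $p\in R$, form $q$ by rounding each coefficient of $up$ to a nearest integer. By the exponential decay, $q\in R$, and its support lies within $O(\log(2+\|p\|_1))$ of the support of $p$. Put $p'=f\cdot(up-q)$. Then
$$p=fq+p',\qquad p'\in R,\qquad\|p'\|_\infty\le\|f\|_1/2.\tag{3.2}$$

(a) Apply (3.2) to each coordinate of $c$. Since $fA=0$, we obtain a chain $c'$ with bounded coefficients and $\ell(c')=\ell(c)$. It is supported on an interval containing $I$ of length $O(|I|+\log(2+\|c\|_1))$.

The elements $t^{-j}\ell(c'_j)$ lie in a fixed finite set. So $\ell(c'_j)$ is the label of a loop at $t^j$ of bounded length. Join these loops by connectors.

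(b) As $R$ is Noetherian, $\ker\ell$ has finitely many generators $\kappa_i$. Write $c=\sum p_i\kappa_i$ and apply (3.2) to each $p_i$. This gives
$$c=\sum_i p_i'\kappa_i+fd$$
for some $d\in\mathcal C$. The coefficients of $fd$ are bounded in terms of $B$, and by (3.1) so are those of $d$.

Hence $c=\sum_jt^j\rho_j$, a finite sum in which every $\rho_j$ lies in a finite subset of $\ker\ell$ depending only on $B$. The chain $c_{<k}-\sum_{j<k}t^j\rho_j$ has the same label as $c_{<k}$. It has bounded coefficients and is supported within a bounded distance of level $k$. Its translate by $t^{-k}$ therefore lies in a fixed finite set. ∎

### 3.3 Geodesics use each level boundedly often

**Lemma 3.2.** *There is $B$ such that the path of any geodesic word has at most $B$ edges of each level, counted with multiplicity.*

*Proof.* Let $n_k$ be the number of edges of level $k$. For an interval $I=[i,j]$, put
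$$\mu=\sum_{k\in I}n_k,\qquad\nu=n_{i-1}+n_{j+1}.$$
We first show that, for a constant $C$ independent of the word and of $I$,
$$\mu\le C(|I|+\nu).\tag{3.3}$$

Assume $\mu>0$. Let $\gamma$ be the subpath from the first to the last edge with level in $I$. It is a shortest path among those with its endpoints and label.

Deleting the edges with level in $I$ from $\gamma$ leaves subpaths of two kinds. A *lower* subpath starts and ends at level $i$, and begins with an edge of level $i-1$. An *upper* subpath starts and ends at level $j+1$, and begins with an edge of level $j+1$. There are at most $\nu$ of these subpaths in total.

Build a new path with the endpoints of $\gamma$ from the following pieces, in order:

1. a loop at $t^i$ whose label is the total label of the deleted edges, given by Lemma 3.1(a);
2. all the lower subpaths;
3. all the upper subpaths.

The connectors needed to join these have total length $O(|I|+\nu)$. Since $A$ is abelian, the new path has the same label as $\gamma$. Minimality of $\gamma$ gives $\mu=O(|I|+\nu+\log(2+\mu))$, which implies (3.3).

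Now fix $k$ and let $\mu_j=\sum_{|i-k|\le j}n_i$. By (3.3),
$$\mu_j\le C(2j+1+\mu_{j+1}-\mu_j).$$
So $\mu_j\le\theta(2j+1+\mu_{j+1})$, where $\theta=C/(C+1)<1$. The sequence $(\mu_j)$ is eventually constant, and iteration gives
$$n_k=\mu_0\le\sum_{j\ge0}(2j+1)\theta^{j+1}.\qquad∎$$

### 3.4 Splicing

Let $\Omega$ be the set of chains of paths that start at $1$ and have at most $B$ edges of each level. The chain of such a path determines its endpoint and label, and hence the element of $G$ that it represents. Write $m\sim m'$ if two chains represent the same element.

By Lemma 3.2, the classes correspond bijectively to the elements of $G$. For the cost $\|m\|_1$, the optimal chains are exactly the chains of geodesic words.

**Lemma 3.3.** *There is $C$ such that, whenever $m\sim m'$ in $\Omega$ and $m$ is optimal,*
$$\|m_{<k}\|_1\le\|m'_{<k}\|_1+C\quad\text{for all }k.$$

*Proof.* This is clear if $m_{<k}=0$. If $m'_{\ge k}=0$, it follows from $\|m\|_1\le\|m'\|_1$. Assume that neither holds, and choose paths $\gamma,\gamma'$ from $1$ to $v$ with chains $m,m'$.

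Take as *pieces* the maximal subpaths of $\gamma'$ made of edges of level $<k$, and the maximal subpaths of $\gamma$ made of edges of level $\ge k$. No piece is the whole of its path. So each piece contains an edge of level $k-1$ or $k$, and there are at most $2B$ pieces.

Every piece starts at level $k$, except that exactly one starts at $1$ if the level of $1$ is not $k$. Likewise, every piece ends at level $k$, except that exactly one ends at $v$ if the level of $v$ is not $k$. When both exceptional pieces exist, they are distinct.

We can therefore join the pieces into a path from $1$ to $v$ through $t^k$, using boundedly many connectors between vertices of level $k$. Its label is
$$\ell(m'_{<k}+m_{\ge k})=\ell(m)-\ell\big((m-m')_{<k}\big).$$
By Lemma 3.1(b), inserting a loop of bounded length at $t^k$ corrects the label to $\ell(m)$. Optimality of $m$ now gives $\|m\|_1\le\|m'_{<k}\|_1+\|m_{\ge k}\|_1+C$. ∎

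### 3.5 Conclusion

Encode $m\in\Omega$ by the configuration $k\mapsto t^{-k}m_k$, whose alphabet is finite.

*The set $\Omega$ is regular.* By Euler's theorem, a non-zero chain with non-negative coefficients comes from a path starting at $1$ exactly when two conditions hold:

- its boundary is $[v]-[1]$ for some vertex $v$;
- its support is connected and contains the vertex $1$.

An automaton reading the levels in increasing order can check the boundary condition from consecutive letters. To check connectedness, it remembers which vertices of the current level are joined through edges already read, and whether a component has already been completed.

*The relation $\sim$ is regular.* Put $c=m-m'$. We must check that $c$ has zero boundary, which is a local condition, and that $\ell(c)=0$. The carries $a_k=t^{-k}\ell(c_{<k})$ start at $0$ and satisfy
$$a_{k+1}=t^{-1}\big(a_k+\ell(t^{-k}c_k)\big).$$
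By Lemma 3.1(b), $\ell(c)=0$ if and only if the carries stay in the finite set $F_B$ and end at $0$.

Now apply Lemma 2.1 with $\delta_k=\|m_k\|_1-\|m'_k\|_1$. Its second hypothesis is Lemma 3.3. We obtain a regular set containing exactly one chain for each $g\in G$, and that chain has norm $|g|_S$. By (2.1), the growth series is rational. This proves Theorem A. ∎

## 4. Counting along fibres

In Sections 4–6, let
$$1\to\langle z\rangle\to G\xrightarrow{\pi}H\to1$$
be exact, with $z$ of infinite order and $H$ hyperbolic. We do not assume that $z$ is central.

Order each fibre of $\pi$ by $g<zg$, and let the distance from $g$ to $z^jg$ be $|j|$. Right multiplication preserves order and distance, and left multiplication preserves distance. The sets $Z_n=\{z^j:|j|\le n\}$ are invariant under conjugation.

Let $T\subset G$ be a finite symmetric set containing $1$ such that $X=\pi(T)$ generates $H$. Lengths $|h|$ and geodesics in $H$ refer to $X$. By the linear isoperimetric inequality for $H$, there is an integer $N\ge1$ such that
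$$\text{two elements of }T^n\text{ in the same fibre are at distance at most }2Nn.\tag{4.1}$$

For $n\ge|h|$, let $\Delta_n(h)$ be the diameter of $T^n\cap\pi^{-1}(h)$. Let
$$L(h)=T^{|h|}\cap\pi^{-1}(h)$$
be the set of values of lifted geodesics to $h$. Write $h^+$ and $h^-$ for its largest and smallest elements, and $\Delta(h)$ for its diameter.

The set $S=TZ_N$ is a symmetric generating set of $G$, and its ball of radius $n$ is $S^n=Z_{nN}T^n$. By (4.1), this ball meets each fibre in an interval. Hence
$$|S^n|=(2nN+1)|X^n|+\sum_{|h|\le n}\Delta_n(h).\tag{4.2}$$

**Lemma 4.1.** *Let $g=s_1\cdots s_{|h|+r}$ with $s_i\in T$ and $\pi(g)=h$, and put $h_i=\pi(s_1\cdots s_i)$. Suppose that $h_{i-1}^{\pm}s_i$ is within distance $C$ of $h_i^{\pm}$ for all $i$ and both signs, where $C$ is an integer. Then*
$$z^{-Cr}h^-\le g\le z^{Cr}h^+.$$

*Proof.* If $|h_i|=|h_{i-1}|+1$, then $L(h_{i-1})s_i\subset L(h_i)$, so $h_{i-1}^+s_i\le h_i^+$. There are at most $r$ other indices, and at those $h_{i-1}^+s_i\le z^Ch_i^+$. Induction gives the upper bound. The lower bound is symmetric. ∎

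## 5. Proof of Theorem B

We choose $T$ so that slightly non-geodesic words widen a typical fibre by an amount that is unbounded but at most logarithmic. This is incompatible with an algebraic growth series.

We use three known facts about $H$. The last two hold for every finite generating set.

**(H1)** $H$ contains a malnormal quasiconvex free subgroup of rank $3$ [DGO, Theorem 2.24 and §4]. This uses the absence of non-trivial finite normal subgroups.

**(H2)** There is $\lambda>1$ such that the sphere of radius $n$ has $\asymp\lambda^n$ elements [Co].

**(H3)** There is an integer $K_0$ with the following property [Ya, Theorem C]. Say that a geodesic *shadows $v$ at $u$* if it passes within $K_0$ of both $u$ and $uv$. For every $v\in H$ there is $\theta<1$ such that only $O((\theta\lambda)^n)$ elements of length $n$ are reached from $1$ by a geodesic that shadows $v$ nowhere.

### 5.1 The generating set

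Let $F=\langle a,b,c\rangle$ be as in (H1), with its free word metric $d_F$. The group $H$ acts on $\langle z\rangle$ by signs. After changing the basis of $F$, we may assume that $c$ acts trivially.

Fix a finite symmetric generating set $X_0$ of $H$, and a nearest-point projection $\operatorname{pr}:H\to F$ for the $X_0$-metric. By quasiconvexity, $\operatorname{pr}$ is coarsely Lipschitz.

The cosets $uF\ne F$ have uniformly bounded projections. Indeed, a large projection would force a long geodesic segment to lie near both $F$ and $uF$. The pigeonhole principle would then give a non-trivial element of $F\cap uFu^{-1}$. Thus there is $M\ge1$ such that
$$d_F(\operatorname{pr}(u),\operatorname{pr}(us))\le M\quad\text{if }s\in X_0,\text{ or if }s\in F\text{ and }u\notin F.\tag{5.1}$$

Choose an even integer $k\ge2M$, and put
$$y=a^kb,\qquad p=a^kc,\qquad q=ca^k,$$
$$Y=\{w\in F:|w|_F\le k\}\cup\{y,p,q\}^{\pm1},\qquad X=X_0\cup Y.$$
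By (5.1), every element of $X_0\cap F$ has $F$-length at most $M$. In particular, $X\cap F=Y$.

As $F$ is free, there is a homomorphism $w\mapsto\tilde w$ lifting $F$ to $G$. Let $T$ consist of:

- a finite symmetric set of lifts of the elements of $X_0$;
- the elements $\tilde w$ for $w\in Y\setminus\{q^{\pm1}\}$;
- the elements $(\tilde qz)^{\pm1}$.

The only element of $T$ over $p$ is $\tilde p$. Since $\tilde a^k$ and $\tilde c$ commute with $z$,
$$\tilde a^k(\tilde qz)^{m-1}\tilde c=z^{m-1}\tilde p^{\,m}.\tag{5.2}$$
The left side is a product of $m+1$ elements of $T$.

We will show that $S=TZ_N$ has transcendental growth series. From now on, the metric $d$ on $H$ and the constants in (H2) and (H3) refer to $X$. Choose an integer $\delta$ such that geodesic triangles are $\delta$-thin in the tripod sense, and put $K=K_0+3\delta$. If a geodesic shadows $v$ at $u$, then every geodesic with the same endpoints passes within $K$ of every vertex of any geodesic from $u$ to $uv$.

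### 5.2 Bottlenecks

**Lemma 5.1.**

(a) *Every geodesic between points of $F$ stays in $F$.*

(b) *A geodesic with endpoints within $K$ of $F$ and no edge in $F$ has length at most $8K+1$.*

(c) *A positive word in $y,p$ is the unique geodesic word for its value.*

*Proof.* Consider a path of length $n$ with no edge in $F$. By (5.1) and $k\ge2M$, the projections of its endpoints are at $d$-distance at most $\lceil n/2\rceil$. This is less than $n$ for $n\ge2$, which proves (a).

The same estimate gives $d(u,\operatorname{pr}(u))\le2K$ when $d(u,F)\le K$. So the length $n$ in (b) satisfies $n\le4K+\lceil n/2\rceil$.

A word of length $n$ as in (c) has $F$-length $n(k+1)$. By (a), any geodesic word for its value is a word in $Y$ of length at most $n$. All its letters must then have $F$-length $k+1$, with no cancellation between them. This determines the word. ∎

**Lemma 5.2.** *There is an integer $P>K$ such that every geodesic passing within $K$ of both $u$ and $uy^{2P}$ passes through $uy^P$.*

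*Proof.* Translate so that $u=y^{-P}$. All bounds in this proof are independent of $P$.

For large $P$, Lemma 5.1 gives a subpath $\gamma$ in $F$ with endpoints within $9K+1$ of $y^{-P}$ and $y^P$. Orient it in that order. Its length is $2P+O(1)$.

Define a homomorphism $\epsilon:F\to\mathbb Z$ by $\epsilon(a)=\epsilon(b)=1$ and $\epsilon(c)=0$. Then $\epsilon(y)=k+1$, while $\epsilon\le k$ on the rest of $Y$. The sum of $\epsilon$ along $\gamma$ is $2P(k+1)+O(1)$. Hence all but boundedly many letters of $\gamma$ equal $y$.

By hyperbolicity, the $i$-th vertex of $\gamma$ is $y^{i-P}u_i$, with $u_i$ in a fixed finite subset of $F$. For large $P$, the first third of $\gamma$ contains a run of letters $y$ along which $u_i=u_{i+j}$ for some $j>0$. Then $u_i$ commutes with $y^j$. Since $y$ is not a proper power in $F$, we get $u_i\in\langle y\rangle$.

Thus, for large $P$, the path $\gamma$ visits a negative power of $y$. Similarly, its last third visits a positive power. By Lemma 5.1(c), it passes through $1$. ∎

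Fix this $P$. A *cut point* of $h$ is a vertex lying on every geodesic from $1$ to $h$, including $1$ and $h$ themselves. If $o$ is a cut point, then
$$L(h)=L(o)L(o^{-1}h),\qquad\Delta(h)=\Delta(o)+\Delta(o^{-1}h).\tag{5.3}$$
Let $\theta<1$ be the constant in (H3) for $v=y^{2P}$.

### 5.3 The contribution of geodesics

**Lemma 5.3.** *The series $\sum_h\Delta(h)x^{|h|}$ extends meromorphically to the disc $|x|<1/(\theta\lambda)$.*

*Proof.* Geodesics with the same endpoints stay a bounded distance apart, so an automaton reading both can track their difference. A position on a geodesic is a cut point exactly when this difference is trivial there for every other geodesic with those endpoints. The languages of geodesics and of shortlex geodesics are regular [E+].

It follows that the following language is regular: all words $u\#v\#w$ such that $uvw$ is a shortlex geodesic and the two marks sit at consecutive cut points. By (5.3), our series is the sum of $\Delta(v)x^{|uvw|}$ over this language.

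Split the language according to the states of a deterministic automaton at the two marks. This writes it as a finite disjoint union of non-empty products $U_j\#V_j\#W_j$ of regular languages. Our series therefore equals
$$\sum_jU_j(x)W_j(x)\sum_{v\in V_j}\Delta(v)x^{|v|},$$
where $U_j(x)$ and $W_j(x)$ are the rational length-generating functions of $U_j$ and $W_j$.

Each $v\in V_j$ is a shortlex geodesic without interior cut points. By Lemma 5.2, it does not shadow $y^{2P}$. So $V_j$ has $O((\theta\lambda)^n)$ words of length $n$. As $\Delta(v)\le2N|v|$, the inner sums converge on the stated disc. ∎

### 5.4 The contribution of other words

Put
$$E_n=\sum_{|h|\le n}\big(\Delta_n(h)-\Delta(h)\big).$$
All terms are non-negative, since $1\in T$.

**Lemma 5.4.** *$E_n/\lambda^n\to\infty$.*

*Proof.* Fix $m\ge 1$, and suppose that a geodesic from $1$ to $h$ shadows $y^{2P}p^my^{2P}$ at $u$. By Lemma 5.2 and the choice of $K$, both $uy^P$ and $uy^{2P}p^my^P$ are cut points of $h$. By Lemma 5.1(c), all geodesics to $h$ follow the same path between these points.

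Thus every word of length $|h|$ in $T$ that projects to $h$ contains $\tilde p^{\,m}$, or its inverse, at the same place. Substituting (5.2) adds one letter and shifts the value by $z^{\pm(m-1)}$. The sign is the same for all these words, since the action on $\langle z\rangle$ factors through $H$. Therefore
$$\Delta_{|h|+1}(h)\ge\Delta(h)+m-1.$$

By (H2) and (H3), this applies to a proportion tending to $1$ of the sphere of radius $n-1$. Since $m$ is arbitrary, the lemma follows. ∎

**Lemma 5.5.** *$E_n=O(\lambda^n\log(n+2))$.*

*Proof.* Choose a geodesic $\gamma_h$ from $1$ to each $h$. Let $\Lambda(h)$ be the least positive integer such that every subpath of $\gamma_h$ of that length shadows $y^{2P}$. Thus $\Lambda(h)\le|h|+1$.

If $\Lambda(h)>j$, split $\gamma_h$ at a subpath of length $j$ that does not shadow $y^{2P}$. By (H2) and (H3), there are $O((n+1)\theta^j\lambda^n)$ such elements $h$ of length $n$. This number is also $O(\lambda^n)$. Summing the smaller bound over $j$ gives
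$$\sum_{|h|=n}\Lambda(h)=O(\lambda^n\log(n+2)).\tag{5.4}$$

Now take a word of length $|h|+r$ in $T$ that projects to $h$. Let $h_1$ and $h_2=h_1\pi(s)$ be consecutive vertices of its path. Since $|h_i|+d(h_i,h)\le|h|+r$, both Gromov products $(h\,|\,h_i)_1$ are at least
$$\tau=|h_1|-r-1.$$
So the part of $\gamma_h$ up to time $\tau$ lies within $\delta$ of every geodesic from $1$ to $h_1$ or $h_2$.

If $\tau\ge\Lambda(h)$, then $\gamma_h[\tau-\Lambda(h),\tau]$ shadows $y^{2P}$. By Lemma 5.2, this subpath contains a common cut point $o$ of $h_1$ and $h_2$. If $\tau<\Lambda(h)$, take $o=1$. In both cases,
$$d(o,h_i)\le l:=\Lambda(h)+r+2\quad(i=1,2),\qquad d(o,h_1)\le l-1.$$

By (5.3), both $h_1^+s$ and $h_2^+$ lie in $o^+T^l$. By (4.1), they are within $2Nl$ of each other. The same holds for $h_1^-s$ and $h_2^-$. Lemma 4.1 now gives
$$\Delta_{|h|+r}(h)-\Delta(h)\le4Nr\big(\Lambda(h)+r+2\big).$$
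Sum over $|h|=n-r$ and then over $r$, using (5.4) and $\sum_r r^2\lambda^{-r}<\infty$. ∎

### 5.5 Conclusion

Let $E(x)=\sum E_nx^n$. By (4.2),
$$\sum_n|S^n|x^n=\sum_n(2nN+1)|X^n|x^n+\frac1{1-x}\sum_h\Delta(h)x^{|h|}+E(x).$$
All these series converge for $|x|<1/\lambda$. The first term on the right is rational by Cannon's theorem. The second is meromorphic at $1/\lambda$ by Lemma 5.3.

Suppose the growth series of $(G,S)$ were algebraic. Then $E$ would have a convergent Puiseux expansion at $1/\lambda$. Hence $E(x)\sim C(1-\lambda x)^\alpha$ as $x\uparrow1/\lambda$, for some $C>0$ and $\alpha\in\mathbb Q$.

Lemma 5.4 gives $(1-\lambda x)E(x)\to\infty$, so $\alpha<-1$. Lemma 5.5 gives
$$(1-\lambda x)E(x)=O\Big(\log\frac1{1-\lambda x}\Big),$$
so $\alpha\ge-1$. This contradiction proves Theorem B. ∎

## 6. Proof of Theorem C

Let the base have genus $g\ge2$, and let the bundle have Euler number $e$. We choose a presentation in which the central contributions cancel along strips between parallel geodesics.

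### 6.1 A presentation

Glue a $2g$-gon and a $(2g+2)$-gon with boundary words
$$r_1=x_1x_2\cdots x_{2g},\qquad r_2=x_0\,x_2^{-1}x_0^{-1}x_1^{-1}\,x_3^{-1}x_4^{-1}\cdots x_{2g}^{-1}.$$
Each letter occurs once with each sign, so the result is a closed oriented surface.

Around its initial vertex, an oriented edge $x$ is followed by the letter that follows $x^{-1}$ in a boundary word. This rule gives the single cycle
$$x_1,\ x_3^{-1},x_4,\ldots,x_{2g-1}^{-1},x_{2g},\ x_0,x_1^{-1},x_2,x_0^{-1},x_2^{-1},\ x_3,x_4^{-1},\ldots,x_{2g-1},x_{2g}^{-1}.$$
So there is one vertex, and the Euler characteristic is $1-(2g+1)+2=2-2g$.

Let $H$ be the fundamental group of this surface. Give the two faces the *weights* $(g+1)e$ and $-ge$. These sum to $e$, so the fundamental group of the bundle is
$$G=\langle x_0,\ldots,x_{2g},z\mid z\text{ central},\ r_1=z^{(g+1)e},\ r_2=z^{-ge}\rangle.$$
Use the notation of Section 4 with $T=\{1,x_0^{\pm1},\ldots,x_{2g}^{\pm1}\}$.

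### 6.2 Walls

Make both faces regular hyperbolic polygons with a common side length. As this length runs from $0$ to $\infty$, the angle sum at the vertex runs from $(4g-2)\pi$ to $0$. Choose the length for which it is $2\pi$. The Cayley graph of $H$ is then the $1$-skeleton of a tiling of $\mathbb H^2$.

Call the perpendicular bisectors of the edges *walls*. A wall crosses each face that it meets through the centre and two opposite sides. Following opposite sides in $r_1$ and $r_2$ gives the single cycle of unoriented edges
$$x_0,\ x_{g+2},x_2,\ x_{g+1},x_1,\ x_{g+3},x_3,\ \ldots,\ x_{2g},x_g.$$
For $g=2$, the cycle closes after $x_1$.

Hence every wall periodically crosses $g$ faces of the first kind and $g+1$ of the second. The total weight in a period is
$$g(g+1)e-(g+1)ge=0.$$
So there is an integer $C_0$ that bounds the absolute total weight of any run of consecutive faces along a wall.

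The walls cut $\mathbb H^2$ into convex $(4g+2)$-gons, one around each vertex, and the Cayley graph is dual to this decomposition. A generic hyperbolic segment crosses no wall twice. Therefore graph distance equals the number of separating walls, and an edge path is geodesic exactly when it crosses no wall twice.

No three walls bound a triangle. Indeed, a wall that cuts a triangle cuts off a smaller triangle, so a minimal triangle would be one of the $(4g+2)$-gons.

The next lemma is an analogue of the exchange condition for Coxeter groups.

**Lemma 6.1.** *For all $h\in H$, $s\in T$ and both signs, $h^\pm s$ is within $C_0$ of $(h\pi(s))^\pm$.*

*Proof.* Take two distinct edges crossing a wall $W$. The faces along $W$ between them form a ladder, whose two sides have equal length. We claim that each side is the unique geodesic between its endpoints.

A side crosses exactly the walls other than $W$ through the centres of these faces. They are distinct, since another wall meets $W$ at most once. So the side is geodesic.

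Any other geodesic with the same endpoints stays in the same open half-plane bounded by $W$, and crosses each of these walls once. Within that half-plane the walls are pairwise disjoint, because there are no triangles. They must therefore be crossed in the same order. At each vertex at most one edge crosses a given wall, so this order determines the path. This proves the claim.

The lemma is trivial for $s=1$. Otherwise put $h'=h\pi(s)$. By symmetry we may assume $|h'|=|h|+1$, so that $L(h)s\subset L(h')$.

Every geodesic from $1$ to $h'$ crosses the wall of the edge $(h,h')$. If it does so at another edge, the claim shows that it then follows one side of a ladder to $h'$. Moving it to the other side gives a geodesic ending with the edge $(h,h')$. This changes its value in $G$ by $z^j$, where $|j|$ is the absolute total weight of the ladder. Thus
$$L(h)s\subset L(h')\subset Z_{C_0}L(h)s,$$
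and the lemma follows. ∎

### 6.3 Counting

Take the generating set $S=TZ_N\cup Z_{N+C_0}$. Its ball of radius $n$ is
$$S^n=\bigcup_{l\le n}Z_{nN+(n-l)C_0}\,T^l.$$
Consider the fibre over $h$, where $|h|\le n$. By (4.1), the term $l=|h|$ meets it in an interval. By Lemmas 4.1 and 6.1, this interval contains the contributions of all the other terms. Hence
$$|S^n|=\sum_{|h|\le n}\big(2nN+2C_0(n-|h|)+1+\Delta(h)\big).$$
Since $H$ has rational growth, it remains to show that $\sum_h\Delta(h)x^{|h|}$ is rational.

Let $\Omega$ be the regular set of geodesic words for $H$, written starting at position $0$. Put $\xi\sim\eta$ if the two words have the same value in $H$. Fix a set-theoretic section $\sigma:H\to G$ with $\sigma(1)=1$. Give a word with value $z^j\sigma(h)$ in $G$ the cost $-j$. The optimal words are then those with value $h^+$.

For $\xi\sim\eta$, let $\xi(k),\eta(k)\in G$ be the values of their parts in positions $<k$, and write
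$$\xi(k)^{-1}\eta(k)=z^{D_k}\sigma(d_k).$$
By hyperbolicity, the $d_k$ lie in a fixed finite set. Both $d_{k+1}$ and $\delta_k=D_{k+1}-D_k$ are determined by $d_k$ and the letters in position $k$. The final value of $D_k$ is the difference of the costs. So hypothesis (1) of Lemma 2.1 holds.

If $\xi$ is optimal, then so is each of its prefixes. Thus $\xi(k)=h_k^+$, where $h_k=\pi(\xi(k))$. Repeated use of Lemma 6.1 gives a constant $C$ with
$$\eta(k)\le(h_kd_k)^+\le z^Ch_k^+\sigma(d_k),$$
so $D_k\le C$. If instead $\eta$ is optimal, then
$$\eta(k)=(h_kd_k)^+\ge z^{-C}h_k^+\sigma(d_k)\ge z^{-C}\xi(k)\sigma(d_k),$$
so $D_k\ge-C$. This is hypothesis (2).

Lemma 2.1 gives a regular set with one word of value $h^+$ for each $h$. Reversing signs gives a regular set with one word of value $h^-$ for each $h$. The triples $(\xi,\eta,\delta)$, where $\xi$ and $\eta$ are the chosen words for $h^-$ and $h^+$, form a regular set in bijection with $H$. For such a triple, $\sum_k\delta_k=\Delta(h)$.

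By (2.1), $\sum_h\Delta(h)x^{|h|}$ is rational. This proves Theorem C. ∎

## 7. The unit-circle hypothesis

The group $(\mathbb Z/2\wr\mathbb Z)\times\mathbb Z$ has the form $A\rtimes\langle t\rangle$, with $A$ annihilated by $2(t-1)$.

**Proposition 7.1.** *The group $(\mathbb Z/2\wr\mathbb Z)\times\mathbb Z$ is not pan-rational.*

*Proof.* Let $H=\mathbb Z/2\wr\mathbb Z$, with the lamps placed on the edges of the line $\mathbb Z$. For $i\in\{0,1\}$, let $u_i$ move one step right and add $i$ to the lamp crossed. Let $T\subset H\times\mathbb Z$ consist of $1$, the elements $(u_i,0)$ and $(u_iu_j,i-j)$, and their inverses.

Then (4.1) holds with $N=1$, so (4.2) holds too. By Theorem A, the first term of (4.2) has a rational generating function. It suffices to show that
$$\sum_{|h|\le n}\Delta_n(h)\asymp\sqrt n\,4^n,$$
since a rational function cannot grow like $(1-4x)^{-3/2}$ as $x\uparrow1/4$.

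For the lower bound, take $h=u_{\epsilon_1}\cdots u_{\epsilon_{2n-1}}$. Pair up the letters, leaving either the first or the last unpaired. This gives $\Delta_n(h)\ge2|\sum(-1)^i\epsilon_i|-2$. The mean of the right side over the $2^{2n-1}$ choices is of order $\sqrt n$.

For the upper bound, by inversion we need only consider $h$ with final position $2n-r\ge0$. A word of length $n$ for $h$ has at most $r$ letters not of the form $u_iu_j$. It makes at most $r/2$ left steps and at most $2n-r/2$ right steps. So the lit lamps lie in one of at most $r+1$ intervals of $\lfloor2n-r/2\rfloor$ edges.

Let $\mu(h)$ be the largest absolute value of an alternating sum of consecutive lamps of $h$. The word has at most $r+1$ runs of letters $u_iu_j$, and at most $r$ of its right steps cross an edge that is crossed more than once. Its central coordinate is therefore at most $(r+1)\mu(h)+2r$ in absolute value.

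By Doob's maximal inequality, the mean of $\mu$ over the lamp configurations on any one of these intervals is $O(\sqrt n)$. The total is thus
$$O\Big(\sum_r(r+1)^2\,2^{2n-r/2}\sqrt n\Big)=O(\sqrt n\,4^n).\qquad∎$$

Two questions about geometric $3$-manifolds are not settled here. One is whether every Nil manifold group is pan-rational. The other is whether Theorem C holds for all Seifert manifolds with hyperbolic base, without passing to a finite cover.
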